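\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Unconditional uniqueness of weak solutions to energy-critical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the defocusing quintic wave equation in three space dimensions has exactly one weak solution of bounded energy for each choice of finite-energy data. We assume no energy inequality, no strong continuity in time, and no additional space-time integrability. The result holds in the whole space, on the torus, and in smooth bounded domains with Dirichlet or Neumann conditions.

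The proof shows that every weak solution has finite Strichartz norm. We measure each frequency on time intervals of $N$ wavelengths and obtain, by induction, a bound independent of $N$. This gives regularity near the times of strong continuity. A category argument then shows that there are no other times.

As a consequence, De Giorgi's variational approximation converges at the critical exponent without extracting subsequences, and all weak solutions inherit the symmetries of the data. We also treat the critical power in every dimension $d\geq3$ and, under a bound on the scaling-critical norm, all supercritical odd powers in dimension three.
\end{abstract}

\vspace{2mm}
\noindent\textbf{AMS subject classification:} 35L71, 35A02, 35B65, 35B06.

\section{Introduction}

This paper concerns the uniqueness of weak solutions to the abstract semilinear wave equation
\begin{align}
u''+\nu u'+Lu+f(u)&=g\quad\text{in }(0,T),\label{eq}\\
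u(0)=u_0,\qquad u'(0)&=u_1.\label{ic}
\end{align}
Here $L$ is a nonnegative self-adjoint operator on $L^2(\Omega)$, for instance the Dirichlet Laplacian of a three-dimensional domain, $\nu$ is a constant, $g$ is a given force, and $f$ grows at most like the fifth power. By a \emph{weak solution} we mean a distributional solution whose energy norm is bounded in time.

The model case is
\begin{equation}\label{model}
u_{tt}-\Delta u+|u|^{p-1}u=0
\end{equation}
in dimension $d\geq3$. The energy-critical exponent is $p=(d+2)/(d-2)$, that is, $p=5$ for $d=3$. Global weak solutions exist for every $p>1$ by compactness \cite{Li,Se}. As conjectured by De Giorgi \cite{DeG}, they can also be obtained as limits of minimizers of the \emph{Weighted-Inertia-Energy-Dissipation} (WIDE) functionals, along subsequences \cite{Se-Ti,St}. Melchionna \cite{Me} used this procedure to construct one solution having the symmetries of the data. The need for subsequences and the restriction to one solution have the same origin: uniqueness for large $p$ is an open problem, see \cite[Section 4.2]{Me} and \cite{St2}.

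In dimension three, uniqueness of weak solutions is classical for $p\leq3$ \cite{Li}, and Ginibre and Velo \cite{Gi-Ve} proved it in $\R^3$ for $p<5$. For $p=5$, after the work of Grillakis \cite{Gr} on smooth data, Shatah and Struwe \cite{Sh-St} and Kapitanski \cite{Ka} constructed global solutions for all finite-energy data. These solutions lie in the Strichartz space $L^5_tL^{10}_x$ and are unique in that class. The same is true in bounded domains, by results of Burq, Lebeau, and Planchon \cite{BLP,Bu-Pl}.

Whether other weak solutions exist at the critical exponent has been decided only under additional assumptions. Struwe \cite{Str} excluded them for smooth data, among solutions satisfying the energy inequality. The closest result to ours is due to Masmoudi and Planchon \cite{Ma-Pl}, who proved uniqueness in $\R^3$ for finite-energy data among solutions satisfying \emph{local} energy inequalities. For $d\geq4$, uniqueness among solutions which are strongly continuous in the energy space was obtained by Planchon \cite{Pl} and by Bulut, Czubak, Li, Pavlovi\'c, and Zhang \cite{BCLPZ}. To our knowledge, for $d=3$ even this weaker statement was open, and in bounded domains the uniqueness of weak solutions was not known for any $p>3$. We refer to \cite{CHS} for recent work on the corresponding question for the Schr\"odinger equation, and to \cite{Qu-Zh} for nonuniqueness in classes of singular solutions of semilinear wave equations.

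The difficulty in dimension three is the following. The difference of two weak solutions solves a linear wave equation with a potential in $L^\infty_tL^{3/2}_x$. In higher dimensions the analogous potential is handled by the endpoint Strichartz estimate \cite{Ke-Ta}. For $d=3$ that estimate is false \cite{Kl-Ma}.

We remove all additional assumptions. \emph{For $d=3$ and $p=5$, every weak solution of \eqref{model} belongs to $L^5_tL^{10}_x$. Hence it is unique, it is continuous in the energy space, and it conserves the energy.} This holds in $\R^3$, on the torus, and in smooth bounded domains (Theorem \ref{thm quintic}). The corresponding statement holds for the critical power in $\R^d$ for every $d\geq3$ (Theorem \ref{thm all d}).

In the first part of the proof we show that a weak solution has finite Strichartz norm near any time at which it is strongly continuous. We work with a single solution, and not with a difference. Let $A(N)$ be the largest Strichartz norm that the part of $u$ with frequencies below $\lambda$ has on a time interval of length $N/\lambda$, the supremum being taken also over $\lambda$. The energy bound alone makes $A(N)$ finite. We prove a superlinear inequality for $A(N)$ whose constants do not depend on $N$, and deduce that $A(N)$ stays small as $N\to\infty$. The point is that a frequency $\mu>\lambda$ has to be estimated on $\mu/\lambda$ separate intervals, but its effect on frequency $\lambda$ is damped by a higher power of $\lambda/\mu$.

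Strichartz estimates on frequency-dependent time intervals are a well-known tool \cite{Ba-Ch,BGT,IKT,Ko-Tz}. Usually the length of the intervals is dictated by the problem, and one pays with a loss of derivatives. Here the length is the parameter of an induction, and no loss remains at the end.

In the second part we remove the continuity assumption. A weak solution is weakly continuous, so by Baire's theorem its restriction to the closed set of singular times has a point of strong continuity. On the complementary intervals the solution is regular and can be controlled by the local theory. It follows that this point is not singular after all. This use of category follows a classical pattern, familiar from the Looman--Menchoff theorem. The defocusing sign enters only here, through the known absence of blow-up for regular solutions, and it cannot be dropped (Remark \ref{rem focusing}).

The method uses a single non-endpoint Strichartz estimate, and this is why it applies in the presence of a boundary. It has two limitations. For supercritical powers we need a bound on the scaling-critical norm, so we do not decide uniqueness in the energy class in that range. For the \emph{damped} quintic equation in a bounded domain we assume the global energy inequality.

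Section \ref{sec main} contains the assumptions and the abstract results with their proofs. Section \ref{sec appl} applies them in dimension three, also to De Giorgi's approximation and to symmetry. Section \ref{sec more} deals with other dimensions and powers. The results quoted from the literature are stated in the appendix.

\section{Notation, assumptions, and main results}\label{sec main}

Let $\Omega$ be an open subset of $\R^3$ or the flat torus $\T^3$. All functions are real-valued. We write $L^a=L^a(\Omega)$, with norm $|\cdot|_a$, and $(\cdot,\cdot)$ for the scalar product of $L^2$. The letters $I,J$ denote compact time intervals, and $|I|$ is the length of $I$.

Let $L$ be a nonnegative self-adjoint operator on $L^2$. We set $X=D(L^{1/2})$ and
\[
H=X\times L^2,\qquad |(v,w)|_H^2=|v|_2^2+|L^{1/2}v|_2^2+|w|_2^2 .
\]
For a trajectory $v$ we write $\bv=(v,v')$. The equation $v''+Lv=0$ generates a strongly continuous group $U(t)$ on the separable Hilbert space $H$.

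The frequencies $\lambda,\mu$ always range over $\{1,2,4,\dots\}$. We define
\[
S_\lambda=\exp(-\lambda^{-2}L).
\]
This operator commutes with $U(t)$ and maps $X^*$ into $X$. By the spectral theorem,
\begin{equation}\label{tail}
|v-S_\lambda v|_2\leq\lambda^{-1}|L^{1/2}v|_2\quad\text{for all }v\in X.
\end{equation}
We assume the following throughout this section.

\begin{description}
\item[(L1)] $X\hookrightarrow L^6$, and $|S_\lambda v|_b\leq C\lambda^{3/a-3/b}|v|_a$ for $1\leq a\leq b<\infty$ and all $\lambda$.

\item[(L2)] There exist $q\in[7/2,4)$ and $r$ with $1/q+3/r=1/2$ such that all solutions of $v''+Lv=0$ satisfy $\|v\|_{L^q(-1,1;L^r)}\leq C|\bv(0)|_H$.

\item[(F)] $\nu\in\R$, $g\in L^1(0,T;L^2)$, $f(0)=0$, and
\[
|f(a)-f(b)|\leq C(1+a^4+b^4)|a-b|\quad\text{for all }a,b\in\R .
\]
\end{description}
No sign condition is imposed on $f$ or $\nu$. We use the notation
\[
Y(I)=L^q(I;L^r),\qquad \gamma(I)=|I|+\|g\|_{L^1(I;L^2)} .
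\]
For $z\in H$ and $0\le\delta\leq1$, let $[z]_\delta$ be the norm in $Y([-\delta,\delta])$ of the first component of $t\mapsto U(t)z$. By (L1)--(L2),
\begin{equation}\label{seminorm}
[S_\lambda z]_\delta\leq C[z]_\delta,\qquad [z]_\delta\leq[\tilde z]_\delta+C|z-\tilde z|_H,\qquad\lim_{\delta\to0}[z]_\delta=0 .
\end{equation}
Finally, let $F(a)=\int_0^af$ and define the energy
\[
E(v,w)=\frac12|w|_2^2+\frac12|L^{1/2}v|_2^2+\int_\Omega F(v)\dd x .
\]

\begin{definition}[Weak and strong solutions]\label{def sol}
A function $u$ is a \emph{weak solution} on $J\subset[0,T]$ if $\bu\in L^\infty(J;H)$ and \eqref{eq} holds in the sense of $X^*$-valued distributions. It is a \emph{strong solution} on $J$ if, in addition, $u\in L^5(J;L^{10})$.
\end{definition}

For a weak solution we have $f(u)\in L^\infty(J;L^2+L^{6/5})\subset L^\infty(J;X^*)$, so that $u''\in L^1(J;X^*)$. Hence $\bu$ has a weakly continuous representative $J\to H$, which we always choose. This gives a meaning to \eqref{ic}, and the bound on $|\bu(t)|_H$ holds for every $t\in J$.

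\subsection{Main result 1: regularity at times of continuity}

\begin{theorem}[Regularity at times of continuity]\label{thm reg}
Let $u$ be a weak solution on $J$, and let $\bu:J\to H$ be strongly continuous at one point $t_0\in J$. Then $u$ is a strong solution on $J\cap[t_0-\delta,t_0+\delta]$ for some $\delta>0$.

In particular, \eqref{eq}--\eqref{ic} has at most one weak solution with $\bu\in C([0,T];H)$.
\end{theorem}

The point $t_0$ may be an endpoint of $J$. This gives the following consequence.

\begin{corollary}[Weak-strong uniqueness]\label{cor ws}
Assume $F(a)\geq-Ca^2$ for all $a\in\R$. Let $v$ be a strong solution and $u$ a weak solution of \eqref{eq}--\eqref{ic} on $[0,T]$. If
\begin{equation}\label{ineq}
E(\bu(t))\leq E(u_0,u_1)+\int_0^t(g-\nu u',u')\dd\tau\quad\text{for a.e. }t\in(0,T),
\end{equation}
then $u=v$.
\end{corollary}

\subsubsection{Preliminary results for the proof of Theorem \ref{thm reg}}

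The first two lemmas are standard. Since $q/r=(q-2)/6$, H\"older's inequality gives
\begin{equation}\label{holder}
|v|_{10}^5\leq|v|_r^q\,|v|_6^{5-q}.
\end{equation}
We abbreviate $M(v;I)=\|v\|_{L^5(I;L^{10})}+\sup_I|\bv|_H$.

\begin{lemma}[Linear estimates]\label{lem lin}
Let $|I|\leq1$ and $\tau\in I$. Let $\bv\in L^\infty(I;H)$ and $v''+Lv=G\in L^1(I;L^2)$. Then $\bv\in C(I;H)$ and
\begin{align}
\|v\|_{Y(I)}&\leq[\bv(\tau)]_{|I|}+C\|G\|_{L^1(I;L^2)},\label{lin1}\\
\sup_{t\in I}|\bv(t)-U(t-\tau)\bv(\tau)|_H&\leq C\|G\|_{L^1(I;L^2)},\label{lin2}\\
M(v;I)&\leq C\big(|\bv(\tau)|_H+\|G\|_{L^1(I;L^2)}\big).\label{lin3}
\end{align}
\end{lemma}

\begin{proof}
Duhamel's formula reads
\[
\bv(t)=U(t-\tau)\bv(\tau)+\int_\tau^tU(t-t')(0,G(t'))\dd t'.
\]
It gives the continuity of $\bv$ and \eqref{lin2}. Together with (L2) and Minkowski's inequality, it gives \eqref{lin1}. Estimate \eqref{lin3} follows from these two and \eqref{holder}.
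\end{proof}

\begin{lemma}[Strong solutions]\label{lem strong}
Let $u$ be a weak solution on $J$ with $|\bu|_H\leq K$, and set $G_u=g-\nu u'-f(u)$.
\begin{description}
\item[i)] $u$ is strong if and only if $u\in Y(J)$. In this case $\bu\in C(J;H)$,
\begin{equation}\label{force}
\|G_u\|_{L^1(I;L^2)}\leq C_K\big(\gamma(I)+\|u\|_{Y(I)}^q\big)\quad\text{for all }I\subset J,
\end{equation}
and $E(\bu(t))=E(\bu(\tau))+\int_\tau^t(g-\nu u',u')$ for all $\tau,t\in J$.
\item[ii)] Two strong solutions $u,v$ on $J$ with $\bu(\tau)=\bv(\tau)$ for some $\tau\in J$ coincide.
\end{description}
\end{lemma}

\begin{proof}
i) We have $|f(u)|\leq C(|u|+|u|^5)$. If $u\in Y(J)$, then \eqref{holder} shows that $u$ is strong and that \eqref{force} holds. If $u$ is strong, then $G_u\in L^1(J;L^2)$, and Lemma \ref{lem lin} gives $u\in Y(J)$ and $\bu\in C(J;H)$. The energy identity is the sum of the linear one and of the chain rule for $\int_\Omega F(u)$. The latter applies because $f(u)u'\in L^1(J\times\Omega)$.

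ii) Let $w=u-v$ and $\tau\in I\subset J$, with $|I|\leq1$. By (F), H\"older's inequality, and \eqref{lin3},
\[
M(w;I)\leq C\big(|I|+\|u\|^4_{L^5(I;L^{10})}+\|v\|^4_{L^5(I;L^{10})}\big)M(w;I).
\]
Thus $w=0$ on $I$ if $|I|$ is smaller than a constant which does not depend on $\tau$. Finitely many steps cover $J$.
\end{proof}

The next lemma is the induction on the length of the intervals.

\begin{lemma}[Doubling]\label{lem doubling}
Let $\theta>1$ and $C_*,\eta>0$ satisfy $4C_*\eta\leq1$ and $(4C_*\eta)^\theta\leq\eta$. Let $A:(0,\infty)\to[0,\infty)$ be nondecreasing, with $A(0+)=0$ and $A(2N)\leq2A(N)$. Assume that
\[
A(N)\leq C_*\big(\eta+A(N)^\theta\big)\quad\text{whenever }A(N)\leq1 .
\]
Then $A(N)\leq2C_*\eta$ for all $N$.
\end{lemma}

\begin{proof}
The bound holds for small $N$. If it holds for $N$, then $A(2N)\leq4C_*\eta\leq1$. Hence $A(2N)\leq C_*(\eta+(4C_*\eta)^\theta)\leq2C_*\eta$.
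\end{proof}

We can now prove the main estimate of the paper.

\begin{proposition}[Regularity criterion]\label{prop crit}
For every $K>0$ there exists $\eta\in(0,1]$ with the following property. If $u$ is a weak solution on $J$, $\gamma(J)\leq\eta$, and
\[
|\bu(t)|_H\leq K,\qquad[\bu(t)]_{|J|}\leq\eta\qquad\text{for all }t\in J,
\]
then $u\in Y(J)$.
\end{proposition}

\begin{proof}
In this proof $C$ may depend on $K$, $L$, $f$, and $\nu$. It does not depend on $\eta$, $N$, the frequencies, or the intervals. Write $u_\lambda=S_\lambda u$ and define
\begin{equation}\label{def A}
A(N)=\sup\big\{\|u_\lambda\|_{Y(I)}\ :\ \lambda\in\{1,2,4,\dots\},\ I\subset J,\ |I|\leq N/\lambda\big\}.
\end{equation}

\emph{Step 1: $A$ is finite.} By (L1),
\[
|u_\lambda(t)|_r\leq C\lambda^{1/2-3/r}|u(t)|_6\leq C\lambda^{1/q}.
\]
Therefore $A(N)\leq CN^{1/q}$. Clearly $A$ is nondecreasing, and splitting an interval into halves gives $A(2N)\leq2A(N)$.

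In Steps 2 and 3 we fix $N$, $\lambda$, and $I\subset J$ with $|I|\leq N/\lambda$, and we write $A=A(N)$.

\emph{Step 2: the high frequencies.} Let
\[
h=u-u_\lambda=\sum_{\mu\geq\lambda}h_\mu,\qquad h_\mu=u_{2\mu}-u_\mu .
\]
By \eqref{tail} we have $|h_\mu(t)|_2\leq C\mu^{-1}$, so the series converges in $L^\infty(I;L^2)$. For $\mu\geq\lambda$, the interval $I$ is the union of $\mu/\lambda$ intervals of length at most $N/\mu$. Hence $\|u_\mu\|_{Y(I)}^q\leq(\mu/\lambda)A^q$. Using this for $\mu$ and $2\mu$, we get
\[
\|h_\mu\|^q_{Y(I)}\leq C\,\frac\mu\lambda\,A^q .
\]
Define $\sigma$ by
\[
\frac1\sigma=\frac qr+\frac{5-q}2=\frac{13-2q}6 .
\]
As $7/2\leq q<4$, we have $1\leq\sigma<6/5$. H\"older's inequality gives $|h_\mu|_{5\sigma}^5\leq|h_\mu|_r^q|h_\mu|_2^{5-q}$. Integrating over $I$, we find
\[
\|h_\mu\|^5_{L^5(I;L^{5\sigma})}\leq C\,\frac\mu\lambda\,\mu^{q-5}A^q=C\lambda^{q-5}\Big(\frac\lambda\mu\Big)^{4-q}A^q .
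\]
Since $q<4$, the fifth roots of these bounds form a convergent geometric series. Thus
\begin{equation}\label{high}
\|h\|^5_{L^5(I;L^{5\sigma})}\leq C\lambda^{q-5}A^q .
\end{equation}

\emph{Step 3: the nonlinear estimate.} We have $|f(u)|\leq C(|u|+|u_\lambda|^5+|h|^5)$. We can therefore write $f(u)=f_0+f_1+f_2$ with
\[
|f_0|\leq C|u|,\qquad|f_1|\leq C|u_\lambda|^5,\qquad|f_2|\leq C|h|^5 .
\]
The operator $S_\lambda$ is bounded on $L^2$ and on $L^6$, uniformly in $\lambda$. Consequently,
\[
\|S_\lambda(g-\nu u'-f_0)\|_{L^1(I;L^2)}\leq C\gamma(J)\leq C\eta
\]
and, by \eqref{holder},
\[
\|S_\lambda f_1\|_{L^1(I;L^2)}\leq C\|u_\lambda\|^q_{Y(I)}\leq CA^q .
\]
For $f_2$ we use (L1) with $a=\sigma$ and $b=2$. As $3/\sigma-3/2=5-q$, estimate \eqref{high} gives
\[
\|S_\lambda f_2\|_{L^1(I;L^2)}\leq C\lambda^{5-q}\|h\|^5_{L^5(I;L^{5\sigma})}\leq CA^q .
\]
Now $u_\lambda''+Lu_\lambda=S_\lambda(g-\nu u'-f(u))$. We apply \eqref{lin1} with any $\tau\in I$. By \eqref{seminorm} and the hypothesis, $[S_\lambda\bu(\tau)]_{|I|}\leq C\eta$. Hence $\|u_\lambda\|_{Y(I)}\leq C(\eta+A^q)$.

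\emph{Step 4: conclusion.} Taking the supremum over $\lambda$ and $I$, we obtain
\[
A(N)\leq C_*\big(\eta+A(N)^q\big)\quad\text{for all }N>0,
\]
where $C_*$ is independent of $N$ and $\eta$. Choose $\eta$ so small that Lemma \ref{lem doubling} applies with $\theta=q$. Then $A(N)\leq2C_*\eta$ for all $N$. Given $\lambda$, the choice $N=\lambda$ allows $I=J$ in \eqref{def A}. Thus $\|u_\lambda\|_{Y(J)}\leq2C_*\eta$ for every $\lambda$. Since $u_\lambda\to u$ in $L^\infty(J;L^2)$, Fatou's lemma gives $u\in Y(J)$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm reg} and Corollary \ref{cor ws}}

Let $K=\sup_J|\bu|_H$, which we may assume positive, and let $\eta$ be given by Proposition \ref{prop crit}. Set $J_\delta=J\cap[t_0-\delta,t_0+\delta]$. By \eqref{seminorm},
\[
\sup_{t\in J_\delta}[\bu(t)]_{|J_\delta|}\leq[\bu(t_0)]_{2\delta}+C\sup_{t\in J_\delta}|\bu(t)-\bu(t_0)|_H .
\]
The right-hand side tends to $0$ as $\delta\to0$, and so does $\gamma(J_\delta)$. For small $\delta$, Proposition \ref{prop crit} and Lemma \ref{lem strong} show that $u$ is strong on $J_\delta$. If $\bu\in C([0,T];H)$, then $u$ is strong on $[0,T]$ by compactness, and uniqueness follows from Lemma \ref{lem strong}. This proves Theorem \ref{thm reg}.

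We turn to Corollary \ref{cor ws}. Since $u\in C([0,T];L^2)$ and $F(a)\geq-Ca^2$, Fatou's lemma shows that $t\mapsto\int_\Omega F(u(t))$ is lower semicontinuous. By weak continuity, so is $t\mapsto E(\bu(t))$. Hence \eqref{ineq} holds for every $t$.

Let $t_0$ be the largest time such that $\bu=\bv$ on $[0,t_0]$, and suppose that $t_0<T$. Subtracting from \eqref{ineq} the energy identity on $[0,t_0]$, we get
\[
\limsup_{t\downarrow t_0}E(\bu(t))\leq E(\bu(t_0)).
\]
By the semicontinuity of the potential term, $\limsup_{t\downarrow t_0}|\bu(t)|_H\leq|\bu(t_0)|_H$. Together with weak continuity, this shows that $\bu$ is strongly continuous from the right at $t_0$. Theorem \ref{thm reg} with $J=[t_0,T]$ and Lemma \ref{lem strong} now give $\bu=\bv$ on some interval $[t_0,t_0+\delta]$, a contradiction.

\subsection{Main result 2: unconditional uniqueness}

To deal with arbitrary weak solutions we need one more assumption. It says that strong solutions cannot blow up, forward or backward in time, while their energy norm stays bounded.

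\begin{description}
\item[(G)] If a weak solution on $[a,b]\subset[0,T]$ is strong on every compact subinterval of $(a,b)$, then it is strong on $[a,b]$.
\end{description}

\begin{theorem}[Unconditional uniqueness]\label{thm uniq}
Assume \emph{(G)}. Then every weak solution on $[0,T]$ is strong. In particular, \eqref{eq}--\eqref{ic} has at most one weak solution. This solution satisfies $\bu\in C([0,T];H)$ and the energy identity.
\end{theorem}

Condition (G) is clearly necessary for all weak solutions, on all subintervals, to be strong. It concerns regular solutions only, so it can be checked by means of the existing theory.

\subsubsection{Preliminary results for the proof of Theorem \ref{thm uniq}}

We recall a classical consequence of Baire's theorem.

\begin{lemma}[Points of strong continuity]\label{lem baire}
Let $\bu$ be a weakly continuous map from $[0,T]$ to a separable Hilbert space $H$, and let $\Sigma\subset[0,T]$ be closed and nonempty. Then the restriction $\bu|_\Sigma$ is strongly continuous at some point of $\Sigma$.
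\end{lemma}

\begin{proof}
Let $(z_j)$ be dense in $H$. For each $n\geq1$, the sets
\[
\Sigma_{n,j}=\{t\in\Sigma:|\bu(t)-z_j|_H\leq1/n\},\qquad j\in\mathbb N,
\]
are closed and cover $\Sigma$. By Baire's theorem, the union $O_n$ of their interiors relative to $\Sigma$ is open and dense in $\Sigma$. By the same theorem there exists $t_0\in\bigcap_nO_n$. For every $n$, the oscillation of $\bu|_\Sigma$ on some neighborhood of $t_0$ is at most $2/n$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm uniq}}\label{sec proof uniq}

Let $u$ be a weak solution on $[0,T]$. Call $t\in[0,T]$ \emph{regular} if $u$ is strong on a neighborhood of $t$ in $[0,T]$. The set $\Sigma$ of the remaining times is closed. We have to show that it is empty.

Suppose not. By Lemma \ref{lem baire}, $\bu|_\Sigma$ is strongly continuous at some $t_0\in\Sigma$. We claim that $\bu$ itself is strongly continuous at $t_0$.

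Let $t_n\to t_0$. Among the points of $\Sigma$ in the closed interval with endpoints $t_0$ and $t_n$, let $\tau_n$ be the closest to $t_n$. Then $\tau_n\to t_0$, and the choice of $t_0$ gives
\begin{equation}\label{taun}
\bu(\tau_n)\to\bu(t_0)\quad\text{strongly in }H .
\end{equation}
Let $I_n$ be the closed interval with endpoints $\tau_n$ and $t_n$. In view of \eqref{taun}, we may assume $\tau_n\neq t_n$. All interior points of $I_n$ are regular. By (G), $u$ is strong on $I_n$.

For $t\in I_n$, let $\phi_n(t)$ be the $Y$-norm of $u$ on the interval with endpoints $\tau_n$ and $t$. The function $\phi_n$ is finite and continuous, and $\phi_n(\tau_n)=0$. By \eqref{lin1} and \eqref{force},
\[
\phi_n\leq\epsilon_n+C\phi_n^q,\qquad\text{where }\ \epsilon_n=[\bu(\tau_n)]_{|I_n|}+C\gamma(I_n).
\]
By \eqref{seminorm} and \eqref{taun}, $\epsilon_n\to0$. For large $n$ we have $C(2\epsilon_n)^q<\epsilon_n$, so $\phi_n$ cannot take the value $2\epsilon_n$. Hence $\|u\|_{Y(I_n)}\leq2\epsilon_n$. Estimates \eqref{lin2} and \eqref{force} now give
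\[
|\bu(t_n)-U(t_n-\tau_n)\bu(\tau_n)|_H\to0 .
\]
By \eqref{taun} and the strong continuity of $U$, we conclude that $\bu(t_n)\to\bu(t_0)$. This proves the claim.

By Theorem \ref{thm reg}, $t_0$ is regular, which contradicts $t_0\in\Sigma$. Thus $\Sigma$ is empty, and $u$ is strong on $[0,T]$ by compactness. The other assertions follow from Lemma \ref{lem strong}.

\section{Applications}\label{sec appl}

In this section $L=-\Delta$, in one of the following settings.
\begin{enumerate}
\item \emph{Whole space:} $\Omega=\R^3$ and $X=H^1(\R^3)$.
\item \emph{Periodic conditions:} $\Omega=\T^3$ and $X=H^1(\T^3)$.
\item \emph{Dirichlet or Neumann conditions:} $\Omega\subset\R^3$ is bounded and smooth, and $X=H^1_0(\Omega)$ or $X=H^1(\Omega)$.
\end{enumerate}
In each case the heat semigroup is contractive on all $L^a$ spaces, and its kernel is bounded by $Ct^{-3/2}$ for $t\leq1$ \cite{Da}. Interpolation and the Sobolev embedding give (L1). Condition (L2) holds for every $q\in[7/2,4)$, see (A1) in the appendix.

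\subsection{The quintic wave equation}

Consider
\begin{equation}\label{quintic}
u_{tt}+\nu u_t-\Delta u+u^5=g,\qquad u(0)=u_0,\quad u_t(0)=u_1 .
\end{equation}

\begin{theorem}[Quintic wave equation]\label{thm quintic}
In settings \emph{1} and \emph{2}, let $\nu\in\R$ and $g\in L^1(0,T;L^2)$. In setting \emph{3}, let $\nu=0$ and $g=0$. Then, for every $(u_0,u_1)\in X\times L^2$, problem \eqref{quintic} has exactly one weak solution
\[
u\in L^\infty(0,T;X)\cap W^{1,\infty}(0,T;L^2).
\]
It belongs to $C([0,T];X)\cap C^1([0,T];L^2)\cap L^5(0,T;L^{10})$ and satisfies the energy identity.
\end{theorem}

\begin{proof}
Existence of a weak solution is classical \cite{Li,Se}. By Theorem \ref{thm uniq}, it suffices to check (G). Let $u$ be as in (G), with $|\bu|_H\leq K$.

Assume first that $\nu=0$ and $g=0$. Fix $\tau\in(a,b)$. By (A4) there is a strong solution $v$ on $[a,b]$ with $\bv(\tau)=\bu(\tau)$. By Lemma \ref{lem strong}, $u=v$ on $(a,b)$. This proves (G).

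Now consider general $\nu$ and $g$ in settings 1 and 2. Let $I\subset(a,b)$ with $|I|\leq1$, and set $\epsilon=\|g-\nu u'\|_{L^1(I;L^2)}$. Let $v$ be the strong solution of $v_{tt}-\Delta v+v^5=0$ having the same data as $u$ at the left endpoint of $I$. By (A5), $\|v\|_{L^5(I;L^{10})}\leq B(K)$.

Given $c>0$, split $I$ into $n=n(K,c)$ consecutive intervals $I_j=[\tau_j,\tau_{j+1}]$ with $\|v\|_{L^5(I_j;L^{10})}\leq c$. For $w=u-v$ and $I'=[\tau_j,t]\subset I_j$, estimate \eqref{lin3} gives
\[
M(w;I')\leq C\big(|\bw(\tau_j)|_H+\epsilon+c^4M(w;I')+M(w;I')^5\big).
\]
Fix $c$ such that $Cc^4\leq1/2$. By continuity in $t$, we get $M(w;I_j)\leq4C(|\bw(\tau_j)|_H+\epsilon)$, provided that the right-hand side is small. By induction on $j$, there exists $\epsilon_0(K)>0$ such that $\epsilon\leq\epsilon_0$ implies $M(w;I_j)\leq1$ for all $j$.

Hence $\|u\|_{L^5(I;L^{10})}\leq B(K)+n$ for all sufficiently short intervals $I\subset(a,b)$, uniformly in their position. This proves (G).
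\end{proof}

\begin{remark}\label{rem focusing}
\emph{Theorem \ref{thm reg} applies to the focusing equation $u_{tt}-\Delta u=u^5$ as well, but unconditional uniqueness fails for it. Krieger, Schlag, and Tataru \cite{KST} constructed solutions on $(0,T]\times\R^3$ which are bounded in $\dot H^1\times L^2$ and concentrate a rescaled ground state as $t\downarrow0$. Extended by its weak limit at $t=0$, such a function is a weak solution that is not strongly continuous at $0$. It therefore differs from the local strong solution with the same data.}
\end{remark}

\subsection{Subcritical and damped equations}

Below the critical growth no structure of $f$ is needed.

\begin{theorem}[Subcritical and damped equations]\label{thm sub}
\mbox{}
\begin{description}
\item[i)] In any of the settings \emph{1--3}, assume \emph{(F)} and $f(a)=o(|a|^5)$ as $|a|\to\infty$. Then every weak solution is strong, and \eqref{eq}--\eqref{ic} has at most one weak solution.
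\item[ii)] In setting \emph{3} with Dirichlet conditions, let $\nu>0$ and let $g\in L^2(\Omega)$ be independent of time. Then \eqref{quintic} has exactly one weak solution satisfying the energy inequality \eqref{ineq}, and this solution is strong.
\end{description}
\end{theorem}

\begin{proof}
i) Let $u$ be as in (G), with $|\bu|_H\leq K$. For every $\epsilon>0$ we have $|f(u)|\leq\epsilon|u|^5+C_\epsilon|u|$. Let $I\subset(a,b)$ with $|I|\leq\min\{1,1/C_\epsilon\}$. By \eqref{holder} and \eqref{lin1},
\[
\|u\|_{Y(I)}\leq C_1+C_1\epsilon\|u\|^q_{Y(I)},
\]
where $C_1$ depends on $K$ and on the data of the equation, but not on $\epsilon$ or $I$. Choose $\epsilon<(2C_1)^{-q}$. By continuity with respect to $I$, we get $\|u\|_{Y(I)}\leq2C_1$ for all such $I$. Thus (G) holds, and Theorem \ref{thm uniq} applies.

ii) A strong solution on $[0,T]$ exists by (A6). The assertion follows from Corollary \ref{cor ws}.
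\end{proof}

\subsection{De Giorgi's approximation and symmetry}\label{sec wide}

Let $u_0,u_1\in H^1(\R^3)$. For $\varepsilon>0$, let $u_\varepsilon$ be the minimizer of the WIDE functional
\[
I_\varepsilon(u)=\int_0^\infty\!\!\int_{\R^3}\mathrm e^{-t/\varepsilon}\Big(\frac{\varepsilon^2}2|u_{tt}|^2+\frac12|\nabla u|^2+\frac16u^6\Big)\dd x\dd t
\]
under the constraints $u(0)=u_0$ and $u_t(0)=u_1$.

\begin{corollary}[Convergence of the whole family]\label{cor wide}
As $\varepsilon\to0$, the whole family $u_\varepsilon$ converges to the global strong solution of \eqref{quintic} with $\nu=0$ and $g=0$. The convergence is weak in $H^1((0,T)\times\R^3)$ and strong in $L^2_{\rm loc}([0,T]\times\R^3)$, for every $T>0$. In particular, the limit conserves the energy.
\end{corollary}

\begin{proof}
By (A8), every sequence $\varepsilon_n\to0$ has a subsequence along which $u_\varepsilon$ converges in this sense to a weak solution. By Theorem \ref{thm quintic}, the limit does not depend on the subsequence.
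\end{proof}

For smooth data, Corollary \ref{cor wide} already follows from \cite{Se-Ti} and \cite{Str}.

Next, let $\iota$ be an isometry of $\Omega$ onto itself, and define either $Rv=v\circ\iota$ or $Rv=-v\circ\iota$. In the spirit of \cite{Me}, we express a symmetry as invariance under $R$.

\begin{corollary}[Symmetry of all weak solutions]
Under the assumptions of Theorem \emph{\ref{thm quintic}}, let $Ru_0=u_0$, $Ru_1=u_1$, and $Rg=g$. Then every weak solution of \eqref{quintic} satisfies $Ru=u$.
\end{corollary}

\begin{proof}
The function $Ru$ is a weak solution with the same data as $u$.
\end{proof}

\section{More examples}\label{sec more}

We now consider
\begin{equation}\label{power}
u_{tt}-\Delta u+f(u)=0\quad\text{in }(0,T)\times\R^d,\qquad f(u)=\kappa|u|^{p-1}u,
\end{equation}
where $d\geq3$ and $\kappa=\pm1$. We assume that the scaling-critical regularity satisfies
\[
s:=\frac d2-\frac2{p-1}\in\Big[1,\frac32\Big).
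\]
This includes the energy-critical power, $s=1$, in every dimension. For $d=3$ it includes all $p\geq5$.

Some symbols take a new meaning in this section. We set $H=\dot H^s(\R^d)\times\dot H^{s-1}(\R^d)$, $D=|\nabla|^{s-1/2}$, and
\[
q=\frac{2(d+1)}{d-1},\qquad m=\frac{d(p-1)}2,\qquad\ell=\frac{(d+1)(p-1)}2 .
\]
We have $\dot H^s\hookrightarrow L^m$. Since $p\geq(d+2)/(d-2)$,
\begin{equation}\label{exponents}
2<q<m<\ell,\qquad q-1<p<m .
\end{equation}
We write $\|\cdot\|_{a,I}$ for the norm of $L^a(I\times\R^d)$ and define
\[
\|v\|_{Y(I)}=\|Dv\|_{q,I}+\|v\|_{\ell,I}.
\]
The seminorms $[z]_\delta$ are defined as before, with this norm. Finally, $S_\lambda$ is now the Fourier multiplier with symbol $\chi(\xi/\lambda)$, where $\chi\in C^\infty_c(\R^d)$ is even and equals $1$ on the unit ball.

A \emph{weak solution} on $J$ is a distributional solution of \eqref{power} with $\bu\in L^\infty(J;H)$. The nonlinearity is meaningful because $p<m$, and $\bu$ is again weakly continuous. A weak solution is \emph{strong} if $u\in Y(J)$.

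By the Strichartz estimates (A2), properties \eqref{seminorm} hold. Moreover, the continuity assertion of Lemma \ref{lem lin} and estimates \eqref{lin1}--\eqref{lin2} hold with $\|DG\|_{q',I}$ in place of $\|G\|_{L^1(I;L^2)}$. Since $1/q'=1/q+(p-1)/\ell$, the chain rule (A3) gives
\begin{equation}\label{chain}
\|Df(v)\|_{q',I}\leq C\|v\|_{\ell,I}^{p-1}\|Dv\|_{q,I}.
\end{equation}
In particular, strong solutions satisfy $\bu\in C(J;H)$.

We also record that \emph{two weak solutions $u,v\in L^\ell(J\times\R^d)$ with $\bu(\tau)=\bv(\tau)$ coincide}. Indeed, $w=u-v=\int_\tau^tw_t$ is bounded in $\dot H^{s-1}\cap\dot H^s$. This space embeds in $L^q$, because $s-1<1/2$ and $q<m$. For $\tau\in I\subset J$, (A2) gives
\[
\|w\|_{q,I}\leq C\|f(u)-f(v)\|_{q',I}\leq C\big(\|u\|_{\ell,I}+\|v\|_{\ell,I}\big)^{p-1}\|w\|_{q,I}<\infty .
\]
Hence $w=0$ on short intervals, and we can iterate.

\subsection{Regularity in the scaling-critical space}

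\begin{theorem}[Regularity at times of continuity]\label{thm reg d}
Let $u$ be a weak solution of \eqref{power} on $J$, and let $\bu:J\to H$ be strongly continuous at $t_0$. Then $u$ is strong on a neighborhood of $t_0$ in $J$. In particular, for both signs $\kappa$, solutions with $\bu\in C([0,T];H)$ are determined by their initial data.
\end{theorem}

\begin{proof}
Let $|\bu|_H\leq K$ and $\eta>0$. By \eqref{seminorm}, after replacing $J$ by a small neighborhood of $t_0$, we may assume that $|J|\leq1$ and $[\bu(t)]_{|J|}\leq\eta$ for all $t\in J$. Constants may depend on $K$, but not on $\eta$.

Define $A(N)$ by \eqref{def A}. The Sobolev and Bernstein inequalities give
\[
|Du_\lambda(t)|_q\leq C\lambda^{1/q},\qquad|u_\lambda(t)|_\ell\leq C\lambda^{1/\ell}.
\]
Hence $A(N)\leq C(N^{1/q}+N^{1/\ell})$. As before, $A$ is nondecreasing and $A(2N)\leq2A(N)$.

Fix $N$, $\lambda$, and $I\subset J$ with $|I|\leq N/\lambda$. Write $A=A(N)$, and define $h$ and $h_\mu$ as in the proof of Proposition \ref{prop crit}. Splitting $I$, we get $\|Dh_\mu\|_{q,I}\leq C(\mu/\lambda)^{1/q}A$. The function $h_\mu$ has frequencies of size $\mu$, and $1/2-s+(d+1)/q=d/m$. For $r\geq q$, Bernstein's inequality therefore gives
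\[
\|h_\mu\|_{L^q(I;L^r)}\leq C\mu^{1/2-s+d/q-d/r}\Big(\frac\mu\lambda\Big)^{1/q}A=C\lambda^{-1/q}\mu^{d/m-d/r}A .
\]
If $r<m$, we can sum over $\mu\geq\lambda$ and obtain
\begin{equation}\label{high d}
\|h\|_{L^q(I;L^r)}\leq C_r\lambda^{d/m-d/r-1/q}A\qquad\text{for }q\leq r<m .
\end{equation}
In particular, $\|h\|_{q,I}\leq C\lambda^{1/2-s}A$.

Write $f(u)=f(u_\lambda)+f_1+f_2$, with $|f_1|\leq C|u_\lambda|^{p-1}|h|$ and $|f_2|\leq C|h|^p$. By \eqref{chain}, $\|DS_\lambda f(u_\lambda)\|_{q',I}\leq CA^p$. Moreover,
\[
\|DS_\lambda f_1\|_{q',I}\leq C\lambda^{s-1/2}\|u_\lambda\|_{\ell,I}^{p-1}\|h\|_{q,I}\leq CA^p .
\]
To estimate $f_2$, consider
\[
\frac1\sigma=\frac{q-1}r+\frac{p-q+1}m .
\]
By \eqref{exponents}, the right-hand side is larger than $1/q'$ for $r=q$, and it equals $p/m<1$ for $r=m$. We can thus fix $r\in[q,m)$ such that $1\leq\sigma\leq q'$. As $|h(t)|_m\leq C$, H\"older's inequality gives $|f_2|_\sigma\leq C|h|_r^{q-1}$. By Bernstein's inequality, the identity $(q-1)q'=q$, and \eqref{high d},
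\[
\|DS_\lambda f_2\|_{q',I}\leq C\lambda^{s-1/2+d/\sigma-d/q'}\|h\|^{q-1}_{L^q(I;L^r)}\leq C\lambda^\beta A^{q-1},
\]
where
\[
\beta=s-\frac12+\frac{dp}m-\frac{d+1}{q'}=\frac{d-1}2+\frac{d(p-1)}m-\frac{d+3}2=0 .
\]
We now apply \eqref{lin1} to $u_\lambda$ and take the supremum over $\lambda$ and $I$. The result is
\[
A(N)\leq C\big(\eta+A(N)^p+A(N)^{q-1}\big)\quad\text{for all }N>0 .
\]
Since $p>q-1>1$, Lemma \ref{lem doubling} applies with $\theta=q-1$ if $\eta$ is small. Hence $u_\lambda$ is bounded in $Y(J)$ uniformly in $\lambda$, and $u\in Y(J)$ by weak lower semicontinuity. The last assertion follows by compactness and by uniqueness in $L^\ell$.
\end{proof}

\subsection{Critical and supercritical defocusing equations}

\begin{theorem}[Unconditional uniqueness in the critical space]\label{thm all d}
Let $\kappa=1$.
\begin{description}
\item[i)] Let $d\geq3$ and $p=(d+2)/(d-2)$. For all data in $\dot H^1\times L^2$, equation \eqref{power} has exactly one distributional solution with $\bu\in L^\infty(0,T;\dot H^1\times L^2)$, and this solution is strong.
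\item[ii)] Let $d=3$ and let $p\geq7$ be an odd integer. Every distributional solution with $\bu\in L^\infty(0,T;\dot H^s\times\dot H^{s-1})$ is strong. Two such solutions with the same data coincide.
\end{description}
\end{theorem}

\begin{proof}
We first check (G). Let $u$ be a weak solution on $[a,b]$ which is strong on the compact subintervals of $(a,b)$. Then $u\in L^\ell((a,b)\times\R^d)$. In case i) this follows from (A4) and uniqueness in $L^\ell$. In case ii) it follows from (A7). By \eqref{lin1} and \eqref{chain},
\[
\|Du\|_{q,I}\leq C\sup_{[a,b]}|\bu|_H+C\|u\|_{\ell,I}^{p-1}\|Du\|_{q,I}\quad\text{for }I\subset(a,b),\ |I|\le1 .
\]
The last term can be absorbed whenever $|I|$ is small, uniformly in the position of $I$. Hence $u\in Y([a,b])$, and (G) holds.

The argument of Section \ref{sec proof uniq} now applies, with Theorem \ref{thm reg d} in place of Theorem \ref{thm reg}. The only change is that \eqref{force} is replaced by $\|Df(u)\|_{q',I}\leq C\|u\|^p_{Y(I)}$, so that $\phi_n\leq\epsilon_n+C\phi_n^p$. Thus every weak solution is strong, and uniqueness follows. Existence in case i) is contained in (A4).
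\end{proof}

By part i) and (A8), Corollary \ref{cor wide} extends with the same proof to the critical power in every dimension $d\geq3$. Part ii) is a counterpart for weak solutions of wave equations of the $L^\infty_tL^3_x$ criterion of Escauriaza, Seregin, and \v Sver\'ak \cite{ESS} for the Navier--Stokes system.

\section{Appendix, known estimates and existence results}

We list here the results from the literature that are used in the proofs. The statements on $\T^3$ follow from those on $\R^3$ by finite speed of propagation.

\begin{description}
\item[(A1)] \emph{Strichartz estimates in dimension three.} Let $1/q+3/r=1/2$. In settings 1--3 of Section \ref{sec appl}, solutions of $v_{tt}-\Delta v=0$ satisfy
\[
\|v\|_{L^q(-1,1;L^r)}\leq C|\bv(0)|_{X\times L^2}.
\]
On $\R^3$ and $\T^3$ this holds for all $q>2$ \cite{Gi-Ve2,Ke-Ta}. In smooth bounded domains, with Dirichlet or Neumann conditions, it holds if $3/q+2/r\leq1$, that is, if $q\geq7/2$ \cite[Theorem 1.1]{BSS}.

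\item[(A2)] \emph{Strichartz estimates in $\R^d$} \cite{Gi-Ve2,Ke-Ta}. In the notation of Section \ref{sec more}, let $v_{tt}-\Delta v=G$ on $I$ and $\tau\in I$. If the right-hand side below is finite, then $\bv\in C(I;H)$ and
\[
\|v\|_{Y(I)}+\sup_I|\bv|_H\leq C\big(|\bv(\tau)|_H+\|DG\|_{q',I}\big).
\]
If $\bv(\tau)=0$, then also $\|v\|_{q,I}\leq C\|G\|_{q',I}$.

\item[(A3)] \emph{Fractional chain rule} \cite{Ch-We}. Let $p>1$, $0<\alpha<1$, and $1<a,b,c<\infty$ with $1/a=1/b+1/c$. Then
\[
\big|\,|\nabla|^\alpha(|v|^{p-1}v)\big|_a\leq C\big|\,|v|^{p-1}\big|_b\,\big|\,|\nabla|^\alpha v\big|_c .
\]

\item[(A4)] \emph{Global strong solutions.} Let $p=(d+2)/(d-2)$. For all data in $\dot H^1\times L^2$, equation \eqref{model} in $\R^d$ has a solution with $\bu\in C(\R;\dot H^1\times L^2)$ and $u\in L^{2(d+1)/(d-2)}(I\times\R^d)$ for every $I$. For $d=3$ it belongs to $L^5(I;L^{10})$ for every $I$ \cite{Ka,Sh-St}. In settings 2 and 3, for all data in $X\times L^2$, there is a solution with $\bu\in C(\R;X\times L^2)$ and $u\in L^5_{\rm loc}(\R;L^{10})$. See \cite{BLP} for Dirichlet conditions and \cite{Bu-Pl} for Neumann conditions.

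\item[(A5)] \emph{Uniform bounds} \cite{Ba-Ge,Tao}. In settings 1 and 2, the solution in (A4) satisfies $\|u\|_{L^5(I;L^{10})}\leq B(K)$ whenever $|I|\leq1$ and $|\bu(\tau)|_{X\times L^2}\leq K$ for some $\tau\in I$.

\item[(A6)] \emph{The damped equation} \cite{KSZ}. Under the assumptions of Theorem \ref{thm sub} ii), for all data in $H^1_0\times L^2$ and all $T>0$, problem \eqref{quintic} has a weak solution in $L^4(0,T;L^{12})$. By interpolation with $L^\infty(0,T;L^6)$, it belongs to $L^5(0,T;L^{10})$.

\item[(A7)] \emph{Supercritical powers} \cite{Ki-Vi}. Let $d=3$, $\kappa=1$, and let $p\geq7$ be odd. Let $u$ solve \eqref{power} on $(a,b)$, with $\bu\in C((a,b);\dot H^s\times\dot H^{s-1})$ and $u\in L^{2(p-1)}(I\times\R^3)$ for all $I\subset(a,b)$. If $\bu$ is bounded in $\dot H^s\times\dot H^{s-1}$, then $u\in L^{2(p-1)}((a,b)\times\R^3)$.

\item[(A8)] \emph{WIDE limits} \cite{Se-Ti}. Let $u_0,u_1\in H^1(\R^d)\cap L^{p+1}(\R^d)$, and let $u_\varepsilon$ minimize the functional of Section \ref{sec wide} on $\R^d$, with potential $|u|^{p+1}/(p+1)$. Every sequence $\varepsilon_n\to0$ has a subsequence along which $u_\varepsilon$ converges weakly in $H^1((0,T)\times\R^d)$ and strongly in $L^2_{\rm loc}([0,T]\times\R^d)$, for all $T$. The limit is a distributional solution of \eqref{model} with data $(u_0,u_1)$, and its energy is bounded in time.
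\end{description}

\end{document}
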